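\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}\newcommand{\A}{\mathbb{A}}\newcommand{\OO}{\mathcal{O}}
\newcommand{\Fl}{\overline{\F}_\ell}\newcommand{\brho}{\bar\rho}\newcommand{\p}{\mathfrak{p}}
\newcommand{\Aa}{\mathfrak{a}}\newcommand{\rr}{\mathfrak{r}}\newcommand{\kk}{\mathbf{k}}
\newcommand{\TT}{\mathbf{T}}\newcommand{\GG}{\mathbf{G}}\newcommand{\ee}{\mathbf{e}}
\newcommand{\Nm}{\mathrm{N}}\newcommand{\BB}{\mathcal{B}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Ind}{Ind}
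\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\nrd}{nrd}\DeclareMathOperator{\End}{End}

\title{Uniformly maximal Galois images for Hida families and\\ modular abelian varieties with restricted ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix a finite set $S$ of primes. We prove that there is a set of primes $\ell$ of density one at which every non-CM abelian variety of $\GL_2$-type over $\Q$ with good reduction outside $S$, of any dimension, has maximal Galois image. For each $\ell$ not dividing $\prod_{q\in S}q(q^2-1)$ there are only finitely many exceptions up to twist. We also prove that, up to twist, all but finitely many non-CM $p$-adic Hida families ($p\ge5$) with tame level supported on $S$ have image containing $\SL_2$ of the adjoint trace ring, unless they are residually induced from one of an explicit finite set of imaginary quadratic fields.
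\end{abstract}

\section{Introduction}
The theorem of Ribet \cite{R85} and Momose \cite{Mo} on a non-CM newform has two halves. Its $\lambda$-adic Galois image is always open in the group allowed by its conjugate self-twists, and for almost all $\lambda$ it is as large as they allow. Lang \cite{La} proved the analogue of the first half for Hida families. The second half has no literal analogue, because a family is tied to one prime. Two questions of uniformity take its place. Do infinitely many forms, such as the weight two members of a Hida family, share a large set of primes at which all their images are maximal? Do almost all Hida families have maximal image? The first is a version of Serre's uniformity question \cite{Se} for abelian varieties of unbounded dimension. We answer both when the ramification is confined to a fixed finite set of primes.

For a single family, Hida \cite{H15} and Lang \cite{La} found congruence subgroups in the image, and Conti, Lang and Medvedovsky \cite{CLM} identified the optimal ring of definition. Extending work of Boston and Mazur--Wiles \cite{MW} and of Fischman \cite{Fis}, they also showed that a large residual image forces a maximal image. None of these results says how often the residual image is large.

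For elliptic curves over $\Q$, Serre's question was settled in the Borel case by Mazur \cite{Ma} and in the split Cartan case by Bilu and Parent \cite{BP}. Ghate and Parent \cite{GP} posed it for abelian varieties of $\GL_2$-type of bounded dimension and settled the case of exceptional subgroups. Dieulefait \cite{Di} studied infinite families, such as the newforms of level $2\cdot3^n$, in which a prime dividing the level exactly once restricts the exceptional primes. We bound the set of bad primes instead of the dimension, assume no semistability, and treat all cases, including the non-split Cartan case. Our theorems say nothing new about elliptic curves, and they are not effective.

The proof rests on non-vanishing modulo $\ell$ of Dirichlet and Hecke $L$-values. The models for Dirichlet characters are the class number theorems of Washington \cite{W78}, Friedman \cite{Fr} and Horie \cite{Ho}, and Sinnott's method \cite{Si}. For anticyclotomic Hecke characters, Hida \cite{H04} introduced Zariski density of CM points, and there are related results in \cite{Fin,Hs,He,BHKO}. Those papers fix $\ell$ and let the conductor grow at one prime. We must let $\ell$ vary, through inert as well as split primes, while the conductor grows at several primes, so we prove what we need directly. We borrow the use of Ratner's theorem from Vatsal \cite{V} and Cornut \cite{Co}, the use of monodromy and Hecke correspondences from Edixhoven \cite{E05}, and linearization from Dani and Margulis \cite{DM}.

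\section{Main theorems and structure of paper}
Let $S$ be a nonempty finite set of primes. An \emph{$S$-number} is a positive integer whose prime factors lie in $S$. The letter $\ell$ denotes a prime with $\ell\geq5$ and $\ell\notin S$, and $\lambda$ denotes a place of $\overline\Q\subset\C$ above $\ell$, with residue field $\Fl$. We write $\omega$ for the mod $\ell$ cyclotomic character, $G_v$ for a decomposition group, and $G_v^u$ for its ramification subgroups in the upper numbering. Uniformizers correspond to arithmetic Frobenius elements. A twist is a twist by a Dirichlet character.

\begin{definition}
Let $A$ be a complete Noetherian local domain with finite residue field, and let $\rho:G_\Q\to\GL_2(A)$ be continuous. The \emph{adjoint trace ring} $A_0$ is the closed subring generated by the elements $\tr\rho(g)^2/\det\rho(g)$. We say that $\rho$ has \emph{maximal image} if its image contains $\SL_2(A_0)$ after conjugation over a finite unramified extension of $A$.
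\end{definition}

In odd residue characteristic no larger ring is possible, since the squares of the traces of $\SL_2(A')$ generate $A'$. For a Hida family, maximal image is understood to include absolute irreducibility of the residual representation, so that the representation is defined over the coefficient ring.

\begin{theorem}\label{mainA}
Let $\mathcal N_S$ be the set of non-CM newforms of weight two, with any Nebentypus, whose level is an $S$-number.
\begin{enumerate}
\item There is a set of primes $\ell$ of natural density one such that $\rho_{f,\lambda}$ has maximal image for every $f\in\mathcal N_S$ and every $\lambda\mid\ell$.
\item Let $\ell$ be any prime not dividing $\prod_{q\in S}q(q^2-1)$. Up to twist, only finitely many $f\in\mathcal N_S$ fail to have maximal image at some $\lambda\mid\ell$.
\end{enumerate}
\end{theorem}

By \cite{R92,KW}, this covers all simple non-CM abelian varieties of $\GL_2$-type over $\Q$ with good reduction outside $S$. It applies in particular to all the weight two members of any non-CM Hida family at once.

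Now let $p\ge5$ be a prime outside $S$. Call an imaginary quadratic field $K$, unramified outside $S\cup\{p\}$, \emph{obstructing} if either $p$, or some $q\in S$ with $q^2\equiv1\pmod p$, fails to split in $K$.

\begin{theorem}\label{mainB}
Consider the primitive cuspidal non-CM $p$-adic Hida families whose tame level is an $S$-number and whose residual representation is not induced from an obstructing field. Up to twist, all but finitely many of them have maximal image.
\end{theorem}

There is no hypothesis of residual irreducibility or regularity. If every prime in $S\cup\{p\}$ is $1$ modulo $4$, there are no obstructing fields. The remarks in section \ref{final} show that the restrictions in both theorems cannot be removed.

We argue by contradiction along a sequence of counterexamples. Section \ref{chars} sets up such sequences. Section \ref{small} shows that a small residual image yields either a Dirichlet $L$-value divisible by $\lambda$ or a Selmer class for an anticyclotomic character. Section \ref{dirichlet} rules out the former. Section \ref{selmer} turns a Selmer class into the vanishing of a sum over CM points, and section \ref{sums} rules this out. Section \ref{final} assembles the proofs.

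\section{Characters of large conductor}\label{chars}
For a quadratic field $K$ write $\OO_K=\Z[\vartheta]$ and $\OO_c=\Z+c\OO_K$. For a prime $r$ let $T_r=K_r^\times/\Q_r^\times$, and let $T_r(c)$ be the image of $(\OO_c\otimes\Z_r)^\times$. We have $T_q(q^2)\cong\Z_q$, and $T_q(q^{a+2})$ is its subgroup of index $q^a$.

For an $S$-number $c$, let $P_c$ be either $(\Z/c)^\times$, or $\Pic(\OO_c)$ with $K$ imaginary and unramified outside $S$. Put $P_\infty=\varprojlim P_c$. This defines finitely many profinite groups, each with an open subgroup isomorphic to $\Z_S=\prod_{q\in S}\Z_q$. The \emph{conductor} of a character of $\prod_{q\in S}T_q(1)$, or of $\varprojlim\Pic(\OO_c)$, is the least $c$ such that it kills all the $T_q(c)$. A character $\nu$ of $P_\infty$ of conductor $c$ has order at least $c/\prod_{q\in S}q^2$. Since $|P_c|\ll c$, its kernel in $P_c$ has bounded order.

If $\alpha\in K^\times$ is a unit at $S$ and $\alpha/\bar\alpha$ is not a root of unity, then $\alpha$ has infinite order in each $T_q(1)$. It therefore generates topologically an open subgroup of $\prod_{q\in S}T_q(1)$. Hence a split prime of $K$ outside $S$ generates an open subgroup of $\varprojlim\Pic(\OO_c)$. Likewise a rational prime outside $S$ generates an open subgroup of $\Z_S^\times$.

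\begin{definition}
The prime $\ell$ is \emph{$M$-good} if $\ell$ generates a closed subgroup of index at most $M$ in $\Z_S^\times$, and a prime above $\ell$ does so in each group $\varprojlim\Pic(\OO_c)$ for which $\ell$ splits in $K$. A sequence $(\ell_n,\lambda_n)$ is \emph{admissible} if all $\ell_n$ are $M$-good for one $M$, and either $\lambda_n$ is constant or $\ell_n\to\infty$.
\end{definition}

Every $\ell$ is $M$-good for some $M$. The elements of $P_\infty$ that generate a subgroup of index at most $M$ form an open and closed set whose measure tends to $1$ as $M\to\infty$. By Chebotarev's theorem, the density of the $M$-good primes also tends to $1$.

We work along an admissible sequence, omit the index $n$, and pass to subsequences without comment. The words \emph{fixed} and \emph{bounded} refer to $n$, and assertions are made for large $n$. Let $\kk$ be a non-principal ultraproduct of the fields $\overline\F_{\ell_n}$. It is algebraically closed, and a polynomial equation holds in $\kk$ exactly when it holds for almost all $n$ in the sense of the ultrafilter.

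\begin{lemma}\label{trace}
Let $\nu:P_c\to\Fl^\times$ have conductor $c\to\infty$, and fix $\kappa\ge1$.
\begin{enumerate}
\item If $g\in P_\infty$ generates a closed subgroup of bounded index, then $\nu(g)\notin\F_{\ell^\kappa}$. The same holds with $\prod_{q\in S}T_q(1)$ in place of $P_\infty$, for any fixed quadratic field.
\item There is a fixed $e_0$ with the following property. Let $e$ be a fixed multiple of $e_0$ and let $H=\ker\nu^e$. Then $|H|$ is bounded. If $\Phi:P_c\to\Fl$ satisfies $\sum_\sigma\nu(\sigma)^{\ell^{\kappa i}}\Phi(\sigma)=0$ for all $i\geq0$, then
\[\sum_{\tau\in H}\nu(\tau)\Phi(\sigma\tau)=0\qquad\text{for all }\sigma\in P_c.\]
\end{enumerate}
\end{lemma}
\begin{proof}
The closure of $\ell^{\kappa\Z}$ has bounded index in $\Z_S^\times$. So the $S$-part of $\ell^\kappa-1$ is bounded, while the $S$-part of the order of $\nu(g)$ tends to infinity. This gives (1).

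The prime-to-$S$ part $e'$ of the order of $\nu$ is bounded and prime to $\ell$. Replacing $\kappa$ by a multiple, assume $e'\mid\ell^\kappa-1$. The closure of $\ell^{\kappa\Z}$ contains $1+e''\Z_S$ for a fixed $S$-number $e''$ divisible by every $q\in S$. Take $e_0=e'e''$. Every character $\nu^{1+ea}$ is then of the form $\nu^{\ell^{\kappa i}}$, and the relation follows from orthogonality on $P_c/H$, whose order is prime to $\ell$. Finally $|H|\le e|\ker\nu|$.
\end{proof}

Fix $K$ imaginary and unramified outside $S$. Let $\p$ be its prime below $\lambda$, and let $\TT$ be its group of finite ideles with trivial component at $\ell$. Fix $m\ge1$, with the convention that \emph{$m=1$ unless $\ell$ is constant and split in $K$}.

\begin{definition}
A character $\chi:G_K\to\Fl^\times$, unramified outside $S\cup\{\ell\}$, has \emph{type $m$} if its restriction to $\TT$ kills the rational ideles and sends each $\alpha\in K^\times$ prime to $\ell$ to $(\alpha/\bar\alpha)^m\bmod\lambda$. Its conductor is that of its restriction to $\prod_{q\in S}T_q(1)$. A \emph{Selmer class} for $\chi$ is a nonzero element of $H^1(K,\chi)$ that is unramified outside $\p$ and, if $\ell$ is inert, vanishes on $G_\p^u$ for $u>1/(\ell-1)$.
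\end{definition}

Suppose $\chi$ has type $m$ and conductor $c\to\infty$. Write $S=S_0\sqcup S_1$, where the $S_0$-part $c_0$ of $c$ is fixed and $v_q(c)\to\infty$ for $q\in S_1$. Fix $q_1\in S_1$. Fix a complex character $\xi_0$ of the finite ideles that kills $\widehat\OO_{q_1^2}^\times$ and equals $(\alpha/\bar\alpha)^m$ on $K^\times$; it exists because $\OO_{q_1^2}^\times=\{\pm1\}$. Its values lie in a fixed number field, whose residue field at $\lambda$ lies in $\F_{\ell^\kappa}$ for a fixed $\kappa$. On $\TT$ we have
\[\chi=\xi_0\nu\bmod\lambda,\]
where $\nu$ is a character of $\Pic(\OO_c)$ of conductor $c$. The conjugates $\chi^{\ell^{\kappa i}}=\xi_0\nu^{\ell^{\kappa i}}$ also have type $m$ and conductor $c$. They have Selmer classes if $\chi$ does. We use the same letter for a finite order character and its Teichm\"uller lift.

\begin{lemma}\label{frob}
Let $\chi$ be as above, and let $v$ be a split prime above $S\cup\{\ell\}$ at which $\chi$ is unramified. Then $\chi(\mathrm{Frob}_v)\notin\F_\ell$. The same holds at $v\in S\cup\{\ell\}$ for a character $\omega^a\nu$ of $G_\Q$, where $\nu$ has conductor an $S$-number $c\to\infty$.
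\end{lemma}
\begin{proof}
Apply Lemma \ref{trace}(1) to $\nu$. If $v\mid\ell$, use that $\ell$ is $M$-good. If $v$ lies above $q\in S$, replace $S$ by $S\setminus\{q\}$.
\end{proof}

\section{From small images to cohomology classes}\label{small}
Say that a residual representation is \emph{large} if its projective image is conjugate to $\PSL_2(\mathbb E)$ or $\PGL_2(\mathbb E)$ for a finite field $\mathbb E\subset\Fl$ with $|\mathbb E|\ge7$. Consider a sequence of non-CM cuspidal eigenforms $f$, with $\rho=\rho_{f,\lambda}$ and semisimple reduction $\brho$, in one of two situations.
\begin{itemize}
\item[(I)] We have $f\in\mathcal N_S$ and $\ell\nmid\prod_{q\in S}(q^2-1)$.
\item[(II)] We have $\ell=p$, the form $f$ is $\lambda$-ordinary of weight at least two, its tame level is an $S$-number, and $\brho$ is not induced from an obstructing field.
\end{itemize}
In (I), either $f$ is ordinary and inertia at $\ell$ acts on $\brho$ with characters $\omega$ and $1$, or it acts by the two fundamental characters of level two and $\brho|_{G_\ell}$ is irreducible \cite[Theorems 2.5, 2.6]{E92}. This section proves the first reduction step.

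\begin{proposition}\label{reduction}
Assume that the least tame level of a twist of $f$ tends to infinity and that $\brho$ is not large. Then one of the following holds along a subsequence.
\begin{itemize}
\item[(a)] We have $L(1-k,\nu)\equiv0\pmod\lambda$ for a fixed $k$ with $2\le k\le\ell$ and Dirichlet characters $\nu$ of order prime to $\ell$, with $\nu(-1)=(-1)^k$ and conductor an $S$-number $c\to\infty$.
\item[(b)] For some fixed $K$ and $m$, there are characters of type $m$ and conductor $c\to\infty$ that have Selmer classes.
\end{itemize}
\end{proposition}
\begin{proof}
\emph{The ramification is unbounded.} Suppose $\brho$ is scalar on $G_q^u$ for a fixed $u>0$ and all $q\in S$. Wild inertia has finite image of order prime to $\ell$, so $\rho$ is also scalar on $G_q^u$. If $\rho|_{G_q}$ is reducible, twisting one constituent to be unramified bounds the conductor at $q$. If it is irreducible, its projective image is $A_4$, $S_4$ or dihedral, and in the last case it comes from a character of bounded conductor of $L^\times/\Q_q^\times$ with $L/\Q_q$ quadratic. There are finitely many such projective representations, and each determines its lifts up to twist. So a twist of $f$ has bounded tame level, contrary to assumption.

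Since $\Q_q$ has finitely many extensions of each degree, the order of the projective image of $\brho$ tends to infinity. By Dickson's classification, $\brho$ is reducible or dihedral. In both cases we use that, for $v\nmid\ell$, every class in $H^1(G_v,\chi)$ is unramified unless $\chi|_{G_v}=\omega$.

\emph{The reducible case.} Here $f$ is ordinary. Write $\brho=\chi_1\oplus\chi_2$, where $\chi_1|_{G_\ell}$ is the reduction of the character on the ordinary line. Then $\chi_1/\chi_2=\omega^{k-1}\nu$ with $2\le k\le\ell$, and $k=2$ in (I). The conductor of $\nu$ tends to infinity. By Lemma \ref{frob}, the odd character $\theta=\chi_2/\chi_1$ is nontrivial on $G_\ell$ and differs from $\omega$ on each $G_q$.

Ribet's lemma \cite{R76} gives a lattice in $\rho$ whose reduction is a non-split extension with subrepresentation $\chi_2$. The ordinary line splits it on $G_\ell$. Its class in $H^1(\Q,\theta)$ is thus everywhere unramified, so $\theta$ occurs in the class group of the field it cuts out. Stickelberger's theorem gives $B_{1,\theta^{-1}}\equiv0$, and the Kummer congruence gives $L(1-k,\nu)\equiv0$; see \cite[Chapters 5, 6]{Wbook}. This is (a).

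\emph{The dihedral case.} Write $\brho=\Ind_K^\Q\psi$, let $\psi'$ be the conjugate of $\psi$, and put $\chi=\psi/\psi'$. In (I) the projective image of inertia at $\ell$ is cyclic of order $\ell\pm1>2$, so $K$ is unramified at $\ell$. In both situations we may therefore fix $K$. The character $\chi$ kills the rational ideles, is tame at $\ell$, and has conductor $c\to\infty$ at $S$. If $K$ is real, take a totally positive unit $\varepsilon\ne1$. Reciprocity gives $\chi_S(\varepsilon)=\chi_\ell(\varepsilon)^{-1}\in\F_{\ell^2}$, which contradicts Lemma \ref{trace}(1).

So $K$ is imaginary, and $\ell$ splits in (II). If $\ell$ splits, then $f$ is ordinary, and we label $\psi$ so that $\psi|_{G_\p}$ is the reduction of the character on the ordinary line. Then $\chi$ equals $\omega^m$ on inertia at $\p$ for some $m\geq1$, with $m=1$ in (I), and $\chi$ has type $m$. If $\ell$ is inert, then $\psi$ is fundamental of level two on inertia, and we label $\psi$ so that $\chi$ has type $1$.

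Let $\varpi$ be a uniformizer of a large enough coefficient ring. Choose a basis in which complex conjugation is $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and $\rho|_{G_K}$ is diagonal modulo $\varpi^a$, reducing to $\mathrm{diag}(\psi,\psi')$, with $a\ge1$ maximal. The maximum exists because $f$ has no CM. The off-diagonal entries divided by $\varpi^a$ define classes $b\in H^1(K,\chi)$ and $b'\in H^1(K,\chi^{-1})$, which complex conjugation exchanges. They are nonzero, since otherwise conjugation by some $\left(\begin{smallmatrix}1&\varpi^ax\\\varpi^ax&1\end{smallmatrix}\right)$ would increase $a$.

We check that $b$ is a Selmer class. Suppose $\chi|_{G_v}=\omega$ with $v\mid q\in S$. By Lemma \ref{frob}, $q$ does not split. As $\chi$ is unramified at $v$ and kills $\Q_q^\times$, we get $q^2\equiv1\pmod\ell$, which is excluded. So $b$ is unramified at $S$.

If $\ell$ splits, then $\chi|_{G_\p}\neq1$ by Lemma \ref{frob}. The ordinary line is therefore congruent to the first axis modulo $\varpi^a$, and it trivializes $b'$ on $G_\p$. Hence $b$ is trivial on $G_{\bar\p}$.

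If $\ell$ is inert, let $\rho'$ be the conjugate of $\rho|_{G_K}$ by $\mathrm{diag}(1,-1)$. Take the fibre product of $\rho\bmod\varpi^{a+1}$ and $\rho'\bmod\varpi^{a+1}$ over their common reduction modulo $\varpi^a$, and reduce it modulo $\varpi$. This gives a self-extension of $\brho|_{G_K}$ with class $2(b,b')$. It is finite flat at $\p$, being a subquotient of a finite flat module. By Fontaine's bound \cite{Fo}, $G_\p^u$ acts trivially on it for $u>1/(\ell-1)$. This proves (b).
\end{proof}

\section{Dirichlet $L$-values}\label{dirichlet}
The following is a version of Sinnott's argument that is uniform in $\ell$.

\begin{proposition}\label{nota}
Alternative (a) of Proposition \ref{reduction} does not occur.
\end{proposition}
\begin{proof}
Let $R(x)=(x\,d/dx)^{k-1}\bigl(x/(1-x)\bigr)$. It satisfies $R(1/x)=(-1)^kR(x)$. Modulo $\ell$ it has a pole at $1$, with leading coefficient $\pm(k-1)!\neq0$, and no other pole. Let $\zeta=e^{2\pi i/c}$. The sum $\sum_a\nu(a)^{-1}R(\zeta^a)$ is a Gauss sum times $L(1-k,\nu)$, so it vanishes modulo $\lambda$. Taking $\ell$-th powers gives the same for the conjugates of $\nu$. Lemma \ref{trace}(2), with $e$ even, yields
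\[\sum_{\tau\in H}\nu(\tau)^{-1}R(\zeta^{a\tau})=0\qquad\text{for all $a$ prime to $S$}.\]

Let $x=(x_\tau)\in(\kk^\times)^H$ be the point defined by the $\zeta^\tau$. Put $s=\prod_{q\in S}q$, and let $D$ be the identity component of the Zariski closure of $x^{s\Z}$. Let $y_\tau$ be the coordinate characters of the torus $D$. They are nontrivial, since each $x_\tau$ has infinite order. By density,
$\sum_\tau\nu(\tau)^{-1}R(x_\tau y_\tau)=0$ as a rational function on $D$.

Suppose the polar divisors $x_1y_1=1$ and $x_\tau y_\tau=1$ share a component. Then $y_\tau^i=y_1^j$ for nonzero integers $i,j$, so $b(i\tau-j)\equiv0\pmod c$ for a fixed $b\neq0$. With $h=|H|$ this gives $b^h(i^h-j^h)\equiv0\pmod c$, whence $i=\pm j$ and $y_\tau=y_1^{\pm1}$. A common pole then forces $x_\tau=x_1^{\pm1}$, that is, $\tau=\pm1$. The terms $\tau=\pm1$ add up to $2R(x_1y_1)$, whose poles are therefore not cancelled. This is a contradiction.
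\end{proof}

\section{Selmer classes and sums over CM points}\label{selmer}
From now on $\chi=\xi_0\nu$ has type $m$ and conductor $c\to\infty$, and $P_c=\Pic(\OO_c)$. All lattices $\Lambda\subset K$ agree with $\OO_K$ at $\ell$. Put $\Nm\Lambda=[\OO_K:\Lambda]\in\Q^\times$ and $\Nm t=\Nm(t\OO_K)$ for $t\in\TT$. Choose $\Omega$ so that $(\C/\Omega\OO_K,dz)$ is defined over a number field unramified at $\lambda$ and has good reduction, with $dz$ a generator of the invariant differentials. The same then holds for every $E_\Lambda=\C/\Omega\Lambda$. Write $\bar E_\Lambda$ for its reduction.

Put $\ee(z)=e^{2\pi iz}$. Let $G$ be the $(m-1)$-st Maass--Shimura derivative of the weight two Eisenstein series $-\frac1{24}+\frac1{8\pi y}+\sum_{a\geq1}\sigma_1(a)\ee(az)$. Put
\begin{equation}\label{phi}
\varphi(\Lambda)=(\Nm\Lambda)^mG(E_\Lambda,dz)=\frac{m!}{2\,\Omega^{2m}}\Bigl(\frac{2\pi}{\sqrt{|d_K|}}\Bigr)^{m-1}\Nm\Lambda\sum_{0\ne\alpha\in\Lambda}\frac{\bar\alpha^{m-1}}{\alpha^{m+1}},
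\end{equation}
with Hecke's summation convention. Then $\varphi(\alpha\Lambda)=(\bar\alpha/\alpha)^m\varphi(\Lambda)$. For an invertible $\OO_c$-ideal $\Lambda$, let $\Lambda^-=q_1\OO_{c/q_1}\Lambda$, a sublattice of index $q_1$, and put
\[h(\Lambda)=\varphi(\Lambda)-\varphi(\Lambda^-).\]
Thus $h(\Lambda)/(\Nm\Lambda)^m$ is a value of $G(z)-q_1^mG(q_1z)$. For $m=1$ this form is holomorphic. For split $\ell$, Katz \cite[\S2.6]{K} identifies its CM values with those of the corresponding $\ell$-adic form. In both cases $h(\Lambda)$ is $\lambda$-integral, and $h(\Lambda)/(\Nm\Lambda)^m$ reduces to a value of the mod $\ell$ form of weight $2m$
\begin{equation}\label{hzero}
h_0=\mathrm{const}+\sum_{a\ge1}a^{m-1}\sigma_1(a)\bigl(\ee(az)-q_1^m\ee(q_1az)\bigr)
\end{equation}
on $\Gamma_0(q_1)$. When $m>1$ this form is defined on the ordinary locus. Set
\[\Sigma(\chi)=\sum_{t\in P_c}\chi(t)\,h(t\OO_c)\in\Fl.\]
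Each term is independent of the representative $t\in\TT$. For $r\mid c$, the character $\chi$ sums to zero over $T_r(c/r)/T_r(c)$. We refer to this as \emph{primitivity}.

\begin{proposition}\label{vanish}
If $\chi$ has a Selmer class, then $\Sigma(\chi)=0$.
\end{proposition}

Let $L/K$ be the cyclic extension cut out by $\chi$. Its degree is prime to $\ell$, and $\chi\neq1,\omega$.

\begin{proof}[Proof when $\ell$ splits]
Let $L_\infty$ be the compositum of $L$ with the $\Z_\ell^2$-extension of $K$. Let $X$ be the Galois group of its maximal abelian pro-$\ell$ extension unramified outside $\p$. The Selmer class remains nonzero over $L_\infty$, so $X^\chi\ne0$. This module has no nonzero pseudo-null submodule \cite[\S5]{Ru91}. By the main conjecture \cite{Ru91,Ru94}, \cite[III.1]{dS}, its characteristic ideal is generated by the $\chi$-branch of Katz's $\ell$-adic $L$-function. So that branch is not a unit.

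Let $\xi=\xi_0\nu$ be the Hecke character lifting $\chi$. The value of the Katz function at $\xi$ is divisible by $\lambda$. By the functional equation \cite[II.6.4]{dS}, so is its value at $\xi\Nm$, which has infinity type $(m+1,1-m)$. By \cite[II.4.14]{dS}, the latter value is a unit times
\[\bigl(1-\xi(\p)\bigr)\bigl(1-\xi(\p)/\ell\bigr)\,\mathcal L,\qquad \mathcal L=\frac{m!}{\Omega^{2m}}\Bigl(\frac{2\pi}{\sqrt{|d_K|}}\Bigr)^{m-1}L(1,\xi^{-1}).\]
The first factor is a unit because $\xi(\p)/\ell^m$ is a unit. The second is a unit because $\xi_0(\p)/\ell$ reduces into $\F_{\ell^\kappa}$ while $\nu(\p)$ does not, by Lemma \ref{trace}(1). Hence $\mathcal L\equiv0$.

Unfolding \eqref{phi} gives $\sum_t\xi(t)\varphi(t\OO_c)=c\mathcal L$. Indeed the local factor at $r\mid c$ is $1$, because the non-units of $\OO_c\otimes\Z_r$ form $r\OO_{c/r}\otimes\Z_r$ and contribute zero by primitivity. Primitivity also gives $\sum_t\xi(t)\varphi(t\OO_c^-)=0$. So $\Sigma(\chi)=0$.
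\end{proof}

The inert case is a Kummer criterion in the style of Coates--Wiles \cite{CW} and Robert \cite{Ro78}, followed by a reduction to weight two.

\begin{proof}[Proof when $\ell$ is inert]
Put $j=\ell-1$ and $\chi'=\chi^\ell$. Then $\chi'$ has a Selmer class, and $\chi'(\alpha)=\alpha^j$ for $\alpha\in K^\times$ prime to $\ell$. Choose an ideal $\Aa$ prime to $6c\ell$ with $\chi'(\Aa)\ne\Nm\Aa$ in $\Fl$. Let $\Theta(z;\Lambda)=\Theta(z;\Lambda,\Aa)$ be the elliptic function of \cite[II.2.3]{dS}. Put $P=1/c$ and $Q=1/\ell$. Then $u=\Theta(P+Q;\OO_K)$ is an elliptic unit of the ray class field $K(c\ell)$, and its conjugate by the Artin symbol of $t^{-1}$, for $t\in\TT$, is $\Theta(tP+Q;t\OO_K)$ \cite[II.2.4]{dS}. Let
\[u_{\chi'}=\sum_{\sigma\in\Gal(L/K)}\chi'(\sigma)^{-1}\otimes(\Nm_{K(c\ell)/L}u)^\sigma\in(\Fl\otimes\OO_L^\times)^{\chi'}.\]

\emph{Step 1.} Let $U=\prod_{v\mid\ell}\OO_{L_v}^\times$, with its usual filtration $U^i$. We claim that $u_{\chi'}$ maps to zero in $(\Fl\otimes U/U^2)^{\chi'}$. This space has dimension at most one: the inertia group in $L/K$ has order $\ell+1$, and $\Fl\otimes U^1/U^2$ is induced from two distinct characters of it.

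Suppose the image is nonzero. Then $u_{\chi'}$ spans the line $(\Fl\otimes\OO_L^\times)^{\chi'}$. By Rubin's theorem \cite[Theorem 3.3]{Ru91}, \cite{Ru94}, the $\chi'$-part of the $\ell$-class group of $L$ has the same order as that of the units modulo elliptic units. So it is trivial. The Selmer class restricts to a nonzero homomorphism on $G_L$, which must then be nonzero on $U$. It kills $U^2$, since $(\ell+1)/(\ell-1)<2$. It is therefore nonzero on $u_{\chi'}$, contradicting global reciprocity.

\emph{Step 2.} The curve $\bar E_{\OO_K}$ is supersingular. Its point $Q$ generates a totally ramified extension $R$ of $W(\Fl)$ of degree $\ell^2-1$, with maximal ideal $\mathfrak m$, and the formal parameter of $Q$ is a uniformizer. The formal logarithm is integral in degrees less than $\ell$. Its truncation evaluated at $Q$ gives an element $\pi$ with $R/\mathfrak m^\ell=\Fl[\pi]/(\pi^\ell)$. The element $\pi$ is the same for all the $E_{t\OO_K}$, because the isogenies induced by inclusions preserve $dz$ and $Q$.

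For $y\in R^\times$, let $\partial(y)$ be the coefficient of $\pi^j$ in $\pi\,d\log y/d\pi$. This is a homomorphism to $\Fl$. It kills $U^2$, whose component at $\lambda$ lies in $1+\mathfrak m^{2\ell-2}$. By Step 1, $\partial(u_{\chi'})=0$.

Put $E_j(z;\Lambda)=\Omega^{-j}\sum_{\alpha\in\Lambda}(z+\alpha)^{-j}$ and $G_j(\Lambda)=\Omega^{-j}\sum_{0\neq\alpha\in\Lambda}\alpha^{-j}$. The expansion of $\Theta$ at $tP$ is a unit power series over $W(\Fl)$. Its logarithmic derivative gives \cite[II.3.1]{dS}
\[\partial\bigl(\Theta(tP+Q;t\OO_K)\bigr)=\pm12\bigl(\Nm\Aa\,E_j(tP;t\OO_K)-E_j(tP;\Aa^{-1}t\OO_K)\bigr).\]
Multiply by $\chi'(t)$ and sum over the ray class group. After removing the unit factors $\Nm\Aa-\chi'(\Aa)$ and $(\ell^2-1)/2$, we obtain
\[\sum_{t\in P_c}\chi'(t)\sum_{a\in(\Z/c)^\times}E_j(atP;t\OO_K)=0.\]
Let $g(\Lambda)=G_j(\Lambda)-G_j(\Lambda^-)$. By M\"obius inversion the inner sum is
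$\sum_{d\mid c,\,q_1\nmid d}\mu(d)(c/d)^jg(t\OO_{c/d})$.
The values of $g$ are integral, and the terms with $d>1$ disappear by primitivity. Thus
\begin{equation}\label{gsum}
\sum_{t\in P_c}\chi'(t)\,g(t\OO_c)=0.
\end{equation}

\emph{Step 3.} Up to a unit, $g$ is the form of weight $\ell-1$ with expansion $\sum_a\sigma_{\ell-2}(a)(\ee(az)-\ee(q_1az))$. Let $\mathrm{Ha}$ be the Hasse invariant and $\theta$ the Ramanujan--Serre operator. Comparing expansions with \eqref{hzero} shows that, up to a unit,
\[\theta g=\mathrm{Ha}^2h_0-h_0^\ell\]
in weight $2\ell$. At a supersingular point, $\theta g$ equals $\frac{j}{12}\mathcal E g$, where $\mathcal E$ is the normalized Eisenstein series of weight $\ell+1$, and $\mathcal E$ does not vanish there.

For $d$ prime to $\ell$, the form $\mathcal E(z)-d\,\mathcal E(dz)$ has the expansion of a weight two form, so it is divisible by $\mathrm{Ha}$. Hence $\Nm\Lambda\cdot\mathcal E(\bar E_\Lambda,dz)$ is independent of $\Lambda$, as Robert observed \cite{Ro80}. Since $(\Nm\Lambda)^\ell=\Nm\Lambda$ in $\F_\ell$, it follows that $g(\Lambda)=C\,h(\Lambda)^\ell$ with $C\ne0$ independent of $\Lambda$. Now \eqref{gsum} says $\Sigma(\chi)^\ell=0$.
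\end{proof}

\section{Non-vanishing of sums over CM points}\label{sums}
Together with Proposition \ref{vanish}, the next statement excludes alternative (b) of Proposition \ref{reduction}.

\begin{proposition}\label{notb}
The sums $\Sigma(\chi^{\ell^{\kappa i}})$, $i\ge0$, do not all vanish.
\end{proposition}

We assume throughout this section that they do. Lemma \ref{trace}(2), applied to $\Phi(t)=\xi_0(t)h(t\OO_c)$, gives
\begin{equation}\label{short}
\sum_{\tau\in H}\chi(\tau)\,h(\tau t\OO_c)=0\qquad\text{for all }t\in\TT.
\end{equation}
We first group the terms into values of one nonzero modular form. We then show that the CM points involved move independently.

\subsection{A relation among values of a modular form}
Let $T_r^1$ be the maximal compact subgroup of $T_r$. The limit of the $P_{c_0c_1}$ over $S_1$-numbers $c_1$ is isomorphic to $\Delta\times\Z_{S_1}$ with $\Delta$ finite. It contains the open subgroup
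\[\Delta_0\times\prod_{q\in S_1}T_q(q^2),\qquad\Delta_0=\prod_{r\in S_0}T_r^1/T_r(c_0).\]
This product injects, because an element of $K^\times/\Q^\times$ lying in every $T_r^1$ is torsion and $T_q(q^2)$ is torsion-free.

Take $e$ divisible by $|\Delta|$ and by each $q\in S_1$, and let $e_1$ be its $S_1$-part. For large $n$, the group $P_c$ is the product of $\Delta$ and a cyclic group, and $H$ is the product of $\Delta$ and a bounded subgroup of the latter. That subgroup lies in the image of $\prod_{q\in S_1}T_q(q^2)$, on which $\nu$ is faithful. Hence $H=\bigsqcup_{i=1}^s\delta_iV$, where
\[V=\prod_{r\in S}V_r=\Delta_0\times\prod_{q\in S_1}T_q(c/e_1)/T_q(c)\]
and $\delta_1=1,\delta_2,\dots,\delta_s\in\TT$ are fixed representatives of $\Delta/\Delta_0$. They have the following property:
\begin{equation}\label{nongeo}
\text{for $i\ge2$, no $\alpha\in K^\times$ satisfies $\delta_i^{-1}\alpha\in\Q_q^\times$ for all $q\in S_1$.}
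\end{equation}
Otherwise we could take $\delta_i$ trivial at $S_1$. A power of $\delta_i$ is trivial in $\Delta$, and the element of $K^\times/\Q^\times$ expressing this is trivial at $S_1$, hence trivial. So $\delta_i$ would lie in every $T_r^1$, and therefore in $\Delta_0$.

Fix a sufficiently divisible $S$-number $N\geq3$. Let $Y$ be the moduli scheme of triples consisting of an elliptic curve, a nonzero invariant differential and a full level $N$ structure, restricted to the ordinary locus if $m>1$. It is a $\mathbb G_m$-torsor over (the ordinary locus of) the modular curve $Y(N)$. Let $\eta=(1,c\vartheta)$, a basis of $\OO_c$, and put $x(t)=(\bar E_{t\OO_c},dz,t\eta)\in Y(\Fl)$.

Up to rational scaling, the lattices $\tau t\OO_c$ and $\tau t\OO_c^-$ with $\tau\in V$ have bounded index in $t\OO_c$. Their positions relative to $t\eta$ do not depend on $t$, and we may take them to be fixed. So there is a form $\Psi$ of weight $2m$ on $Y$, a linear combination of fixed translates of $h_0$, with
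\[\Psi(x(t))=\Nm(t\OO_c)^{-m}\sum_{\tau\in V}\chi(\tau)h(\tau t\OO_c).\]
With $a_i=\chi(\delta_i)(\Nm\delta_i)^m\ne0$, relation \eqref{short} becomes
\begin{equation}\label{rel}
\sum_{i=1}^sa_i\Psi(x(\delta_it))=0\qquad\text{for all }t\in\TT.
\end{equation}
The sequence of forms $\Psi$ defines a form over $\kk$. If $\ell$ is constant, we may take $\Psi$ and the $a_i$ to be fixed.

\begin{lemma}\label{nonconst}
Every component of $Y(N)_\kk$ has a cusp at which the expansion of $\Psi$ is not constant.
\end{lemma}
\begin{proof}
For $r\in S$, let $w_r$ be the function on the tree of $\PGL_2(\Q_r)$ that equals $\chi(\tau)$ at $[\tau\OO_c]$ for $\tau\in V_r$, and zero elsewhere. Suppose $V_r\ne1$. Define a vertex $o_r$ as follows. It is $[\OO_{c/e_1}]$ if $r\in S_1$. For $r\in S_0$ it is $[\OO_K]$ if $r$ is unramified in $K$, and $[\rr]$ if $r\OO_K=\rr^2$.

The support of $w_r$ lies in the ball about $o_r$ whose boundary contains $[\OO_c]$. There is a second boundary vertex that shares a neighbour with $[\OO_c]$ and has $w_r\neq1$. If $r\mid c$, this is primitivity. Otherwise $r$ is ramified, and any other neighbour of $o_r$ will do. Choose an end of the tree such that the rays from both vertices to it pass through $o_r$. Each component of $Y(N)$ has a cusp whose toric direction agrees with these ends modulo $N$.

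At that cusp, regard the Tate curve as the lattice $\Z+\Z z$. Up to rational scaling, each commensurable lattice is $\Z+\Z(z+b)/a$ for a unique $a\in\Q_{>0}$ and $b\in\Q/a\Z$. The terms coming from the lattices $\Lambda^-$ cancel by primitivity. Up to a constant, the expansion of $\Psi$ is therefore
\[\sum_{a,b}\Bigl(\prod_{r\in S}w_r(a,b)\Bigr)a^{-m}\sum_{l\geq1}l^{m-1}\sigma_1(l)\,\ee\bigl(l(z+b)/a\bigr),\]
where the outer sum runs over lattices that agree with $\Z+\Z z$ away from $S$.

On the ball about $o_r$, the valuation $v_r(a)$ is largest at the boundary vertices whose ray to the chosen end passes through $o_r$. Let $a_*$ have this largest valuation at every $r$. For $l$ prime to $S$, only $a=a_*$ contributes to the coefficient of $\ee(lz/a_*)$. That coefficient is
\[a_*^{-m}\,l^{m-1}\sigma_1(l)\prod_{r\in S}\ \sum_{\beta\in\Q_r/\Z_r}w_r(a_*,a_*\beta)\,\ee(l\beta).\]
By the choice of the two vertices, the function $\beta\mapsto w_r(a_*,a_*\beta)$ is not invariant under translation by $1/r$. This is also clear when $V_r=1$. So the factor at $r$ is nonzero for $l$ in some unit residue class modulo a power of $r$. By Dirichlet's theorem, we can choose a prime $l$ in all these classes with $l(l+1)\ne0$ in $\kk$.
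\end{proof}

\subsection{Avoiding small isogenies}
Let $B=\End(\bar E_{\OO_K})\otimes\Q$. It is $K$ if $\ell$ splits, and the quaternion algebra ramified at $\ell$ and $\infty$ if $\ell$ is inert. It acts on the rational Tate modules $K_r$ for $r\ne\ell$. An isogeny $\bar E_\Lambda\to\bar E_{\Lambda'}$ is a nonzero $\beta\in B$, integral at $\ell$, with $\beta\Lambda_r\subset\Lambda_r'$ for all $r\ne\ell$. Its degree is $\nrd(\beta)\Nm\Lambda/\Nm\Lambda'$.

We say that we are in the \emph{rank two case} if $\ell$ splits or $\ell\to\infty$. Then the isogenies of bounded degree between two of our curves span a lattice of rank at most two. For inert $\ell$ this holds because the degree form has rank two modulo $\ell$, so the Gram determinant of three such isogenies is a bounded multiple of $\ell$. The number of isogenies of a given bounded degree $D$ is then at most six times the number of divisors of $D$.

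Let $\BB_d$ be the set of pairs $(i,\beta)$, written simply $\beta$, such that $i\ge2$, the element $\beta\in B$ is integral at $\ell$, the element $\gamma=\delta_i^{-1}\beta$ preserves $\OO_{c_0}\otimes\Z_r$ for $r\notin S_1\cup\{\ell\}$, and $\nrd(\beta)/\Nm\delta_i\in\{1,\dots,d\}$. For a lattice $\Lambda$ equal to $\OO_{c_0}$ away from $S_1$, put
\[\|\beta\|_\Lambda=\max_{q\in S_1}\bigl(\text{operator norm of $2\gamma_q-\tr\gamma_q$ with respect to }\Lambda_q\bigr).\]
An isogeny $\bar E_\Lambda\to\bar E_{\delta_i\Lambda}$ of degree at most $d$ lies in $\BB_d$ and has $\|\beta\|_\Lambda\le1$.

Conversely, suppose $\|\beta\|_\Lambda\le X$ with $X\ge1$. Since $(2\gamma-\tr\gamma)^2=(\tr\gamma)^2-4\det\gamma$, each $2\gamma_q$ has norm at most $X$. So $2\prod_{q\in S_1}q^{\lceil\log_qX\rceil}\beta$ is an isogeny. Let $n_d(X)$ be the maximum over $\Lambda$ of the number of $\beta\in\BB_d$ with $\|\beta\|_\Lambda\le X$. It follows that there are constants $C_d$, independent of $n$ and $X$, such that
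\begin{equation}\label{count}
n_d(1)\le C_d\ \text{ in all cases},\qquad n_d(X)\le C_d(1+\log X)^{|S|}\ \text{ in the rank two case}.
\end{equation}
The second bound holds for each fixed $X$ and large $n$.

Let $s_1=\prod_{q\in S_1}q$. For $b\in\Z_{S_1}$ put $t_b=(1+qb_q\vartheta)_{q\in S_1}\in\TT$. For $0\le j\le J=\frac12\min_{q\in S_1}v_q(c)$, put $\Lambda(b,j)=t_b\OO_{c/s_1^j}$.

\begin{lemma}\label{linear}
There is a constant $C$, depending only on $S$, with the following property. For fixed $d$ and $X\ge1$ and for large $n$, we have for all $0<\varepsilon\le1$ and $0\le j\le J$
\[\vol\bigl\{b\in\Z_{S_1}:\|\beta\|_{\Lambda(b,j)}\le\varepsilon\text{ for some }\beta\in\BB_d\bigr\}\le C\,(\varepsilon/X)^{1/2}\,n_d(X).\]
\end{lemma}
\begin{proof}
Let $\Lambda_0=\OO_{c_0s_1}$. If $\|\beta\|_{\Lambda_0}=0$, then $\beta$ commutes with $K$ and so lies in $K$, contradicting \eqref{nongeo}. The $\beta$ with $\|\beta\|_{\Lambda_0}\le1$ lie in a fixed finite set. This is clear for constant $\lambda$. If $\ell\to\infty$, they lie in $K$, because the isogenies of bounded degree coming from $K$ already span a lattice of rank two. Hence $\|\beta\|_{\Lambda_0}\ge\varepsilon_0$ on $\BB_d$ for a fixed $\varepsilon_0>0$.

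Given $\beta$, choose $q$ at which $\|\beta\|_{\Lambda_0}$ is attained. Let $\left(\begin{smallmatrix}x&y\\z&-x\end{smallmatrix}\right)$ be the matrix of $2\gamma_q-\tr\gamma_q$ in the basis $f_1=1$, $f_2=q\vartheta$. The lattice $\Lambda(b,j)_q$ has basis $f_1+b_qf_2,\ q^af_2$, where $a=v_q(c)-j-1\to\infty$. In this basis the matrix entries are
\[\pm(x+b_qy),\qquad q^ay,\qquad q^{-a}(z-2b_qx-b_q^2y).\]
Let $\phi(b_q)$ be the maximum of their absolute values. The last entry shows that $\sup\phi>X$ for large $n$, uniformly in $\beta$ and $j$.

A polynomial $P$ of degree at most two on a ball $D\subset\Z_q$ satisfies
$\vol\{|P|\le\varepsilon\}\ll(\varepsilon/\sup_D|P|)^{1/2}\vol D$; see \cite{KT}.
Write $\{\phi\le X\}$ as a disjoint union of maximal balls. On the ball of $q$ times the radius around each of them, $\sup\phi>X$. Applying the inequality there gives
\[\vol\{\phi\le\varepsilon\}\le C(\varepsilon/X)^{1/2}\vol\{\phi\le X\}.\]
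The sublevel sets of $b\mapsto\|\beta\|_{\Lambda(b,j)}$ are products over $S_1$, so they satisfy the same inequality. Now sum over $\beta$, noting that each $b$ lies in at most $n_d(X)$ of the sets $\{\|\beta\|\le X\}$.
\end{proof}

\subsection{The rank two case}
\begin{proof}[Proof of Proposition \ref{notb} when $\ell$ splits or $\ell\to\infty$]
Apply Lemma \ref{linear} and \eqref{count} with $\varepsilon=1$, $j=0$ and $X$ large. For each $d$ and large $n$, there is $t$ such that $\bar E_{t\OO_c}$ has no isogeny of degree at most $d$ to any $\bar E_{\delta_it\OO_c}$ with $i\ge2$. Let $d$ grow slowly with $n$.

Let $\Xi\subset Y(\kk)^s$ be the set of all points $(x(\delta_it))_i$ defined by sequences $t=(t_n)$. Relation \eqref{rel} holds on $\Xi$. Let $\Xi'\subset\Xi$ consist of the points whose first curve is not isogenous over $\kk$ to any of the others. We have just shown that $\Xi'$ is nonempty.

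The first curve takes infinitely many $j$-invariants on $\Xi'$. Indeed, for fixed $a$, replacing $t$ by $t\tau$ with $\tau\in T_{q_1}(c/q_1^a)$ preserves $\Xi'$. It produces $q_1^a$ sublattices of index $q_1^a$ in one lattice, and at most $6(a+1)$ of them give isomorphic curves. So the Zariski closure of $\Xi'$ has an irreducible component $Z$ on which the first $j$-invariant is not constant. Let $E_1,\dots,E_s$ be the curves at the generic point of $Z$. Then $E_1$ is not geometrically isogenous to any other $E_i$, since otherwise a modular polynomial would vanish on $Z$.

Choose a prime $r\nmid N$ that splits in $K$, is invertible in $\kk$, and differs from the primes $l$ chosen in the proof of Lemma \ref{nonconst}. Consider the Lie algebra of the geometric monodromy group on $\prod_iT_rE_i$. By Igusa's theorem, its $i$-th projection is $\mathfrak{sl}_2$ if $j(E_i)$ is not constant, and it is zero otherwise. If it did not contain the first factor, Goursat's lemma would show that its projection to some pair $(1,i)$ is the graph of an isomorphism. Descend the curves to a finitely generated field. Its Galois group normalizes this graph, so $V_rE_1$ and $V_rE_i$ are projectively isomorphic. Their determinants agree, so they are isomorphic over a finite extension. The isogeny theorem \cite{Fa,Z} then makes $E_1$ and $E_i$ isogenous, which is false. Hence the monodromy group contains $\Gamma(r^a)\times1\times\dots\times1$ for some $a\ge1$, where $\Gamma(r^a)=\ker(\SL_2(\Z_r)\to\SL_2(\Z/r^a))$.

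Consider the finite \'etale cover of $Z$ that classifies cyclic subgroups $C_i\subset E_i$ of order $r^{a+1}$. Taking quotients maps it to $Y^s$. Let $\rr\mid r$. Each point of $\Xi\cap Z$ has the lift $C_i=E_i[\rr^{a+1}]$, which maps into $\Xi$. These lifts are dense in some component of the cover, so \eqref{rel} holds for the quotients on that component. By monodromy, we may replace $C_1$ by any cyclic $C_1'$ with $rC_1'=rC_1$ while keeping the other $C_i$. Subtracting the two relations gives
\[\Psi(x/C)=\Psi(x/C'),\]
where $x$ is the triple with curve $E_1/rC_1$, and $C\ne C'$ are two subgroups of order $r$.

The $j$-invariant of $x$ is transcendental over $\kk$, the form $\Psi$ is homogeneous, and $\SL_2(\F_r)$ is doubly transitive on lines. So this identity holds for all $C,C'$ on a whole component of $Y(N)$. Apply it to the $r$ non-toric quotients of a Tate curve, whose parameters differ by the $r$-th roots of unity. At every cusp of the component containing the quotients, it shows that the coefficient of $\ee(lz/a_*)$ in $\Psi$ vanishes whenever $r\nmid l$. This contradicts Lemma \ref{nonconst}.
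\end{proof}

\subsection{A fixed inert prime}
For a fixed inert prime there are only finitely many supersingular points, so Zariski density is not available. We use Ratner's theorem \cite{Ra} in Tomanov's arithmetic form \cite[Theorem 1]{To}. Let $\mathbf H$ be a semisimple $\Q$-group, $\Gamma$ an $S_1$-arithmetic subgroup, and $U\subset\mathbf H(\Q_{S_1})$ a group generated by one-parameter unipotent subgroups. The theorem says that $\overline{\Gamma U}=\Gamma P'$, where $P'\supset U$ has finite index in $\mathbf P(\Q_{S_1})$ for a connected $\Q$-subgroup $\mathbf P$.

\begin{proof}[Proof of Proposition \ref{notb} when $\ell$ is constant and inert]
Let $\A'$ be the ring of finite adeles away from $\ell$, and identify $B^\times(\A')$ with $\GL_2(\A')$ through a basis of $K\otimes\A'$. An element $g$ of this group defines a point of $Y$: the curve prime-to-$\ell$ isogenous to $\bar E_{\OO_K}$ whose Tate module has basis $g$, with the differential induced by $dz$. Write $\Psi(g)$ for the value there. The point $x(t)$ corresponds to $t\eta$. Let $\Gamma_0\subset B^\times$ consist of the elements congruent to $1$ modulo the maximal ideal at $\ell$. Then $\Psi$ is a locally constant function on the compact space $\Gamma_0\backslash B^\times(\A')$.

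Choose $0<\varepsilon_d\le1$ with $\sum_{d,j\ge1}CC_d\,\varepsilon_d^{1/2}j^{-2}<1$. By Lemma \ref{linear} with $X=1$, there are $d_n\to\infty$ and $b=b_n$ such that
\begin{equation}\label{far}
\|\beta\|_{\Lambda(b,j)}>\varepsilon_d\,j^{-4}\qquad\text{for all }d\le d_n,\quad\beta\in\BB_d,\quad1\le j\le J.
\end{equation}
Put $g_n=t_b\eta$. By compactness, $\beta_{i,n}\delta_ig_n\to z_i$ for suitable $\beta_{i,n}\in\Gamma_0$. For $y\in\Q_{S_1}$, the matrix of $1+yc\vartheta$ in the basis $\eta$ tends to $u(y)=\left(\begin{smallmatrix}1&0\\y&1\end{smallmatrix}\right)$. Passing to the limit in \eqref{rel} gives
\[\sum_ia_i\Psi(z_iu(y))=0\qquad\text{for all }y\in\Q_{S_1}.\]

Let $\GG$ be the norm one group of $B$. The functions $g\mapsto\Psi(gz_i)$ on $\GG(\Q_{S_1})$ are left invariant under an $S_1$-arithmetic subgroup. Apply the theorem to $\GG^s$ and $U=\{(z_iu(y)z_i^{-1})_i\}$. The group $\mathbf P$ projects onto each factor, since the proper connected $\Q$-subgroups of $\GG$ are tori. By Goursat's lemma and the Skolem--Noether theorem, either $\mathbf P$ contains the first factor, or its projection to some pair $(1,i)$ is the graph of conjugation by some $\beta\in B^\times$.

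In the second case, $\gamma=z_i^{-1}\beta z_1$ commutes with every $u(y)$. So $2\gamma_q-\tr\gamma_q$ is strictly lower triangular for all $q\in S_1$. Scale $\beta$ by an integer so that it is integral at $\ell$ and $\gamma$ is integral elsewhere. Put $\beta_n=\beta_{i,n}^{-1}\beta\beta_{1,n}$. Then $g_n^{-1}\delta_i^{-1}\beta_ng_n\to\gamma$, so $\beta_n\in\BB_d$ for a fixed $d$. In the basis $g_n$, the lattice $\Lambda(b,j)_q$ is $\Z_q\oplus q^{-j}\Z_q$. Hence $\limsup_n\|\beta_n\|_{\Lambda(b,j)}\le2^{-j}$ for each $j$. This contradicts \eqref{far} when $j$ is large.

So $\mathbf P$ contains the first factor. Since $\GG(\Q_{S_1})$ has no proper subgroup of finite index, $P'$ contains that factor too. Thus $\Psi(gz_1)$ is constant for $g\in\GG(\Q_{S_1})$. By strong approximation, it is constant for $g\in\GG(\A')$.

An element of $\GG(\Q)$ multiplies $\Psi$ by $\zeta^{\pm2}$, where $\zeta\in\mu_{\ell+1}$ is its residue at $\ell$. Every $\zeta$ occurs, again by strong approximation, so the constant is zero. The points $gz_1$ cover all the supersingular points of one component of $Y(N)$. On that component $\Psi$ is therefore divisible by the Hasse invariant. As its weight is $2<\ell-1$, it vanishes there. This contradicts Lemma \ref{nonconst}.
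\end{proof}

\section{Proof of the main theorems}\label{final}
Propositions \ref{reduction}, \ref{nota}, \ref{vanish} and \ref{notb} combine to give the following.

\begin{proposition}\label{large}
Along an admissible sequence in situation (I) or (II), if the least tame level of a twist of $f$ tends to infinity, then $\brho$ is large for all large $n$.
\end{proposition}

Suppose $\brho$ is large. After conjugation, the commutator subgroup of its image is $\SL_2(\mathbb E)$, and $\mathbb E$ is the residue field of the adjoint trace ring of any deformation. Theorem C of \cite{CLM} states that, when $|\mathbb E|\ge7$ and the residual image contains $\SL_2(\mathbb E)$, a conjugate of the image contains $\SL_2(A_0)$. It applies to finitely ramified representations of $G_\Q$. So a large residual image implies maximal image, for newforms and for Hida families.

\begin{proof}[Proof of Theorem \ref{mainA}]
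For (2), suppose there are exceptions in infinitely many twist classes. Replacing the forms by Galois conjugates, we may keep $\lambda$ fixed. There are finitely many newforms of bounded level, so the least level of a twist tends to infinity. This contradicts Proposition \ref{large}.

For (1), fix $M$, and suppose that infinitely many $M$-good primes $\ell_n$ admit an exception $(f_n,\lambda_n)$. By Proposition \ref{large}, infinitely many of the $f_n$ are twists of one newform. This contradicts Ribet's theorem \cite[Theorem 3.1]{R85} that a non-CM newform has large residual image at almost all $\lambda$. So for each $M$, only finitely many $M$-good primes admit an exception. The density of the $M$-good primes tends to $1$, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainB}]
Suppose there are exceptional families in infinitely many twist classes. In each, choose a classical member of weight at least two. It has no CM, and it has the same residual representation as the family. Its twists by characters of conductor prime to $p$ have the same tame levels as the corresponding twists of the family. There are finitely many families of bounded tame level, so the least tame level of a twist tends to infinity. This contradicts Proposition \ref{large} in situation (II).
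\end{proof}

\begin{remark}
The restrictions in both theorems reflect real congruences. Let $K$ be imaginary and unramified outside $S$, and let $q\in S$ be inert in $K$ with $q\equiv-1\pmod\ell$. Every form with CM by $K$ and level prime to $q$ has $a_q=0$. Level raising at $q$ \cite{Dia} therefore gives non-CM forms with dihedral reduction in infinitely many twist classes.

If $p$ does not split in $K$, the weight one theta series of finite order characters unramified at $p$ are $p$-ordinary. They lie in Hida families \cite{Wi}. A CM family comes from a field in which $p$ splits, so these families have no CM once the projective image has order greater than four.
\end{remark}

\begin{remark}
The set of families in Theorem \ref{mainB} can be infinite up to twist. Take $S=\{q\}$ with $p\equiv q\equiv1\pmod4$, so that there are no CM families and no obstructing fields. Let $\varepsilon$ have conductor $q^a$ and order $q^{a-1}$. By the Eichler--Selberg formula, the trace of $T_p$ on $S_2(q^a,\varepsilon)$ is $-1-\varepsilon(p)$ plus a $\Z[1/6]$-combination of values $\varepsilon(x)$, where $x^2-tx+p\equiv0\pmod{q^a}$ and $t^2<4p$.

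The $q$-adic valuation of $x^{q-1}-1$ is bounded by that of a nonzero resultant. So $\varepsilon(p)$ and all these $\varepsilon(x)$ have order tending to infinity with $a$. For large $a$, the trace from $\F_p(\varepsilon)$ to $\F_p(\mu_q)$ kills them and does not kill $-1$. Thus there is an ordinary newform of level $q^a$ and character $\varepsilon$, and it has minimal level among its twists.
\end{remark}

\end{document}
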